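# Type I blow-up for subcritical heat equations with rough or vanishing potentials on arbitrary open sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the type I blow-up estimate for all solutions, of either or changing sign, of $u_t=\operatorname{div}(A(x)\nabla u)+V(x)|u|^{p-1}u$ with Dirichlet conditions, in the whole Sobolev subcritical range. The domain is an arbitrary open set, $A$ and $V$ are only measurable, and $V$ may vanish. Near the blow-up time the constant depends neither on the solution nor on the domain. The result extends to nonlinearities without scale invariance and to gradient systems with unequal diffusions. For continuous potentials with polynomial-type zeros on $C^1$ domains, we also exclude blow-up at the zeros and determine the exact constant.

## 1. Introduction

Let $p_S=(N+2)/(N-2)$ for $N\ge3$ and $p_S=\infty$ for $N\le 2$. Throughout,
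$$1<p<p_S,\qquad \beta=\frac1{p-1},\qquad \sigma=4\beta+2-N .$$
The condition $p<p_S$ is equivalent to $\sigma>0$. Consider
$$u_t=\operatorname{div}(A(x)\nabla u)+V(x)|u|^{p-1}u\ \text{ in }\Omega\times(0,T),\qquad u|_{\partial\Omega}=0,\qquad u(0)=u_0\in L^\infty(\Omega),\tag{1.1}$$
where $T$ is the maximal existence time. If $T<\infty$, the blow-up is of *type I* when
$$\|u(t)\|_\infty\le C(T-t)^{-\beta}.\tag{1.2}$$

### Known results

The following results all concern the Laplacian, $A=I$.

* For $V\equiv1$ and convex domains, Giga and Kohn [7] proved (1.2) if $u\ge0$ or $(3N-4)p<3N+8$. Giga, Matsui and Sasayama [8] removed these restrictions.
* Cheng and Zheng [2, Theorem 1.1] proved (1.2) for $V\in C^1(\overline\Omega)$ with $V\ge c>0$, on smooth bounded convex domains, with $N\ge 3$.
* Quittner's Liouville theorem [18] gives (1.2) for nonnegative solutions without convexity. For sign-changing solutions, Miura, Takahashi and Zhanpeisov [15] removed convexity when $V\equiv1$ and $\Omega$ is uniformly $C^{2+\alpha}$.
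* On $\mathbb R^N$, Hamza and Zaag [11] obtained the ODE rate for the nonlinearity $|u|^{p-1}u\log^a(2+u^2)$, and Zhanpeisov [22] treated systems of Gross–Pitaevskii type. Neither needs a sign condition.
* For vanishing potentials, blow-up at zeros of $V$ has been excluded for nonnegative solutions that are monotone in time, and in some radial cases; see Guo and Souplet [9] and the account in their Remark 1.2. For the approach to $V=|x|^\alpha$ through Liouville theorems, see [16, 10].

### Results

For a measurable function $W:\mathbb R^N\to[0,1]$ put $W_r(a)=\operatorname{ess\,sup}_{B_r(a)}W$. We call $W$ **$\Lambda$-admissible** if
$$0<W_{2r}(a)\le\frac{\Lambda}{|B_r|}\int_{B_r(a)}W\qquad\text{for all }a\in\mathbb R^N,\ r>0.\tag{1.3}$$
Every measurable $W$ with $\Lambda^{-1}\le W\le1$ is admissible. So is $\min(1,|P|^\alpha)$ for every polynomial $P\not\equiv0$ and $\alpha>0$ (see Section 2). A function on $\Omega$ is admissible if it has an admissible extension, which we then fix. In (1.1), a bounded $V$ can be normalized to $V\le1$ by multiplying $u$ by a constant.

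**Theorem 1.** *Let $\Omega\subset\mathbb R^N$, $N\ge1$, be any open set. Let $A$ be measurable and symmetric with $\Lambda^{-1}I\le A\le\Lambda I$, let $V$ be $\Lambda$-admissible, and let $u$ solve (1.1).*

*(a) If $T<\infty$, then for all $0<t<T$ and a.e. $x\in\Omega$,*
$$V(x)|u(x,t)|^{p-1}\le V_{\sqrt{T-t}}(x)\,|u(x,t)|^{p-1}\le\frac{C}{T-t}.$$
*Here $C$ depends only on $N,p,\Lambda$ and a bound for $T^\beta\|u_0\|_\infty$. For $t$ close to $T$ one can take $C=C(N,p,\Lambda)$. In particular, (1.2) holds for every measurable $V$ bounded between two positive constants.*

*(b) If $\Lambda^{-1}\le V\le1$, $u_0\in H^1_0\cap L^\infty(\Omega)$ and $T\le\infty$, then for $0<t<T$,*
$$\|u(t)\|_\infty\le C(N,p,\Lambda)\Big(t^{-\beta}+(T-t)^{-\beta}+\|\nabla u_0\|_2^{4\beta/\sigma}\Big).$$

The estimate in (b) is scale invariant. Part (a) follows from a theorem for systems, with unknown $u=(u_1,\dots,u_m)$:
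$$\partial_tu_i=\operatorname{div}(A_i(x)\nabla u_i)+f_i(x,u),\qquad u|_{\partial\Omega}=0,\qquad u(0)=u_0\in L^\infty(\Omega;\mathbb R^m).\tag{1.4}$$
We assume the following, with constants $\Lambda\ge1$, $\Gamma\ge0$, $\theta>2$ and $1<q\le p<p_S$.

* **(H1)** Each $A_i$ is measurable and symmetric, with $\Lambda^{-1}I\le A_i\le\Lambda I$.
* **(H2)** $f=\nabla_\xi F(x,\xi)$ with $F(x,0)=0$. The function $f$ is measurable in $x$ and locally Lipschitz in $\xi$, uniformly in $x$.
* **(H3)** There are a $\Lambda$-admissible $W$ and a function $h$ on $[0,\infty)$ with $h(0)=0$, $h(1)=1$ and
$$k^{q-1}h(s)\le h(ks)\le k^{p-1}h(s)\qquad(k\ge1,\ s>0),$$
such that, on $\Omega\times\mathbb R^m$,
$$|f(x,\xi)|\le\Lambda W(x)|\xi|h(|\xi|)+\Gamma,\qquad \xi\cdot f(x,\xi)-\theta F(x,\xi)\ge\Lambda^{-1}W(x)|\xi|^2h(|\xi|)-\Gamma .$$

**Theorem 2.** *Let $\Omega$ be any open set, assume (H1)–(H3), and let $u$ solve (1.4) with $T<\infty$. Then for all $0<t<T$ and a.e. $x\in\Omega$,*
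$$W_{\sqrt\tau}(x)\,h(|u(x,t)|)\le\frac{C_*}{\tau},\qquad \tau=\min(T-t,\tau_0).$$
*The constant $C_*$ depends only on $N,m,p,q,\theta,\Lambda$. The number $\tau_0\in(0,1]$ depends in addition on $\Gamma$ and on upper bounds for $\|u_0\|_\infty$ and $T$.*

This is the ODE rate, since positive solutions of $y'=yh(y)$ satisfy $h(y)\asymp(T-t)^{-1}$. Theorem 2 includes the following examples.

* $f=V(x)g(u)$, where $V$ is admissible, $g$ is locally Lipschitz, and $g(s)\sim|s|^{p_0-1}s\,L(|s|)$ as $|s|\to\infty$, with $1<p_0<p_S$ and $L$ any slowly varying function. Karamata's theorems give (H3) for $q<p_0<p$ and $2<\theta<p_0+1$. This covers the perturbations of the logarithmic nonlinearity of size $|u|^{p_0}\log^b(2+u^2)$, $a-1\le b<a$, which are left open in [11].
* $\partial_tu_i=d_i\Delta u_i+\partial_iF(u)$ with arbitrary $d_i>0$, where $F\in C^2$ is homogeneous of degree $p+1$ and positive away from $0$.

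With a little regularity, the unweighted estimate (1.2) holds even when $V$ vanishes, and the constant can be identified.

**Theorem 3.** *Let $\Omega$ be a bounded $C^1$ domain and $A=I$. Let $V=\chi|P|^\alpha$, where $\chi\in C(\overline\Omega)$ is positive, $P\not\equiv0$ is a real polynomial and $\alpha>0$. If $u$ solves (1.1) with $T<\infty$, then $u$ stays bounded near every zero of $V$ in $\overline\Omega$, the estimate (1.2) holds, and*
$$\lim_{t\to T}\,(T-t)\max_{\overline\Omega}V|u(\cdot,t)|^{p-1}=\frac1{p-1}.$$

The choice $P=1$ gives every positive continuous potential.

### What is new

Theorem 1(a) contains the blow-up rate theorems of [2], [8] and [15]. It needs no regularity of the boundary, of $V$ or of $A$, and no positive lower bound on $V$. Its asymptotic constant is universal. Theorem 2 removes, in addition, any asymptotic homogeneity of the nonlinearity and the equality of the diffusions. Theorem 3 excludes blow-up at zeros of $V$ without any assumption of sign, symmetry or monotonicity, though for a narrower class of potentials than in [9].

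The range $p<p_S$ cannot be enlarged in general. Type II blow-up occurs for $p=p_S$ when $N=4$ [20], and for every $p>p_S$ [19].

The proofs in [2, 8, 11, 15] rest on exact or approximate monotonicity of the Giga–Kohn energy. That computation differentiates the domain and the coefficients along dilations. We instead test the equation only with multiples of $u_t$ and $u$, using the weight
$$\exp\Big(-\varepsilon\,\frac{r^2+|x-a|^2}{b-t}\Big)$$
with a small $\varepsilon$. No boundary terms and no derivatives of coefficients appear. The remaining error is controlled by $\int_{\mathbb R^N}(r^2+|x|^2)^{-1-2\beta}dx$, which is finite exactly when $p<p_S$.

Several ingredients are classical. The absorption of errors by a test function vanishing at the final time is as in [14]. The smallness of $u_t$ after a subcritical rescaling goes back to Giga [5]. Lemma 5 is an inequality of Fefferman–Phong type (compare [21]). Step 3 of Proposition 8 is a form of the doubling argument of [17].

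## 2. Preliminaries

In Sections 2–4 we assume (H1)–(H3). Unless stated otherwise, constants $C,c$ there depend only on $N,m,p,q,\theta,\Lambda$. Solutions are extended by zero outside $\Omega$. Spatial integrals with no indicated domain are over $\Omega$. We write
$$\mathsf a(v)=\sum_iA_i\nabla v_i\cdot\nabla v_i,\qquad e(v)=\tfrac12\mathsf a(v)-F(x,v),\qquad D(v)=|\nabla v|^2+W|v|^2h(|v|).$$

### Solutions

Let $S_i(t)$ be the semigroup of the form $\int A_i\nabla v\cdot\nabla v$ on $H^1_0(\Omega)$, and let $S=\operatorname{diag}(S_i)$. On every open set, the kernel of $S_i$ satisfies Aronson's bound ([1], [3, Chapter 3])
$$0\le S_i(t;x,y)\le Ct^{-N/2}e^{-|x-y|^2/(Ct)},\qquad\int S_i(t;x,y)\,dy\le1 .\tag{2.1}$$
A *solution* of (1.4) is the maximal solution of
$$u(t)=S(t)u_0+\int_0^tS(t-s)f(\cdot,u(s))\,ds$$
that is bounded on $\Omega\times[0,b]$ for each $b<T$. The contraction principle gives existence and uniqueness, and $\|u(t)\|_\infty\to\infty$ as $t\to T$ if $T<\infty$. In smooth settings this is the classical solution.

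### The natural amplitude at scale $r$

Condition (1.3) gives $W_{2r}(a)\le\Lambda W_r(a)$ and
$$\big|\{x\in B_r(a):W(x)\ge W_r(a)/(2\Lambda)\}\big|\ge|B_r|/(2\Lambda).\tag{2.2}$$
Conversely, these two properties imply (1.3) with constant $4\Lambda^3$, and both survive the truncation $W\mapsto\min(1,W)$. The function $|P|^\alpha$ satisfies (1.3), by translation, dilation and compactness in the space of polynomials of bounded degree. Hence $\min(1,|P|^\alpha)$ is admissible. Note also that $W(x)\le W_r(x)$ at every Lebesgue point $x$ of $W$.

The function $h$ is an increasing homeomorphism of $[0,\infty)$. Define an amplitude $U$ and an energy $\mathcal E$ by
$$r^2W_r(a)\,h\big(U(a,r)\big)=1,\qquad\mathcal E(a,r)=r^{N-2}U(a,r)^2 .$$
For $W\equiv1$ and $h(s)=s^{p-1}$, these are $U=r^{-2\beta}$ and $\mathcal E=r^{-\sigma}$.

**Lemma 4.** *Let $\nu=(2+\log_2\Lambda)/(q-1)$. For $k\ge1$, $r>0$ and $x,a\in\mathbb R^N$,*
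$$ck^{-\nu}U(a,r)\le U(a,kr)\le k^{-2\beta}U(a,r),\qquad\mathcal E(a,kr)\le k^{-\sigma}\mathcal E(a,r),\tag{2.3}$$
$$U(x,r)\le C(1+|x-a|/r)^\nu\,U(a,r).\tag{2.4}$$
*For $r\le1$ we have $U(a,r)\ge r^{-2\beta}$ and $\mathcal E(a,r)\ge r^{-\sigma}$.*

*Proof.* The inverse $H=h^{-1}$ satisfies $H(1)=1$ and $k^\beta H(s)\le H(ks)\le k^{1/(q-1)}H(s)$. We have $U(a,r)=H\big(1/(r^2W_r(a))\big)$. All the claims now follow from
$$W_r(a)\le W_{kr}(a)\le\Lambda k^{\log_2\Lambda}W_r(a),\qquad W_r(a)\le W_{r+|x-a|}(x),\qquad W\le1.\qquad\square$$

**Lemma 5.** *For $B=B_r(a)$, $v\in H^1(B;\mathbb R^m)$ and $0<\eta\le1$,*
$$r^{-2}\int_B|v|^2\le C\eta^{1-p}\int_BD(v)+C\eta^2\mathcal E(a,r).$$

*Proof.* Let $\Sigma$ be the set in (2.2) and $U=U(a,r)$. Since $|\Sigma|\ge c|B|$, Poincaré's inequality gives
$$\int_B|v|^2\le Cr^2\int_B|\nabla v|^2+C\int_\Sigma|v|^2 .$$
At a point of $\Sigma$ where $|v|>\eta U$, we have $h(|v|)\ge\eta^{p-1}h(U)$, and so $Wh(|v|)\ge\eta^{p-1}/(2\Lambda r^2)$. Therefore, on $\Sigma$,
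$$|v|^2\le\eta^2U^2+2\Lambda r^2\eta^{1-p}\,W|v|^2h(|v|).$$
Integrating over $\Sigma$ finishes the proof. $\square$

### Energy identities

The next lemma justifies our computations on rough and unbounded domains.

**Lemma 6.** *Let $v_0\in L^\infty(\Omega)$ and $g\in L^\infty(\Omega\times(0,b))$. Put $v(t)=S(t)v_0+\int_0^tS(t-s)g(s)\,ds$ and $\omega=e^{-|x-a|/\sqrt b}$. Then $\omega v\in C((0,b];H_0^1)\cap H^1_{\rm loc}((0,b];L^2)$, and*
$$\sup_{0<t\le b}\int(|v|^2+t|\nabla v|^2)\omega^2+\int_0^b\!\!\int t|v_t|^2\omega^2\le C\int|v_0|^2\omega^2+Cb\int_0^b\!\!\int|g|^2\omega^2.\tag{2.5}$$
*Let $\zeta(x,t)$ be locally Lipschitz, with $|\zeta|+|\nabla\zeta|+|\zeta_t|=O(\omega^2)$ locally uniformly in $t\in(0,b)$. Then $\int\mathsf a(v)\zeta$ is locally absolutely continuous in $t$, and for a.e. $t$,*
$$\int\mathsf a(v)\zeta=\int(g-v_t)\cdot v\,\zeta-\sum_i\int v_i\,A_i\nabla v_i\cdot\nabla\zeta,\tag{2.6}$$
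$$\frac12\frac d{dt}\int\mathsf a(v)\zeta=\int(g-v_t)\cdot v_t\,\zeta-\sum_i\int\partial_tv_i\,A_i\nabla v_i\cdot\nabla\zeta+\frac12\int\mathsf a(v)\zeta_t.\tag{2.7}$$

*Proof.* Suppose first that $v_0$ and $g$ are also square integrable. The $L^2$ theory of nonnegative self-adjoint operators shows that $v$ is a weak solution, with
$$v\in C([0,b];L^2)\cap L^2(0,b;H^1_0)\cap C((0,b];H_0^1),\qquad\sqrt t\,v_t\in L^2(0,b;L^2).$$
Testing with $v\zeta$ gives (2.6).

The $A_i$ do not depend on $t$. Hence a time mollification $v^\delta$ solves the equation with source $g^\delta$, and $v^\delta_t\in H^1_0$. Testing with $v_t^\delta\zeta$ and letting $\delta\to0$ gives (2.7) in integrated form.

We have $|\nabla\omega|\le b^{-1/2}\omega$. So (2.6) with $\zeta=\omega^2$ and Gronwall's lemma bound $\sup_t\int|v|^2\omega^2+\iint|\nabla v|^2\omega^2$ by the right side of (2.5). Next, (2.7) with $\zeta=t\omega^2$ gives
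$$\frac d{dt}\int t\,\mathsf a(v)\omega^2+\int t|v_t|^2\omega^2\le Cb\int|g|^2\omega^2+C\int|\nabla v|^2\omega^2 .$$
Integrate this from times $t_n\to0$ chosen so that $t_n\|\nabla v(t_n)\|_2^2\to0$. This proves (2.5).

For general data, multiply $v_0$ and $g$ by $1_{B_n(0)}$. The corresponding solutions converge pointwise to $v$ by (2.1). Applying (2.5) to differences shows that they form a Cauchy sequence for the norm on its left side. All the assertions pass to the limit. $\square$

## 3. The energy inequality

Fix
$$c_0=\frac1{4\Lambda}\min\Big(\frac12-\frac1\theta,\ \frac1\theta\Big),\qquad\varepsilon=\frac{c_0}{4\Lambda^2}.$$
For a solution $u$ with $T\le\infty$ and a time $0<t_0<T$, put
$$K(t_0)=\sup_{a\in\mathbb R^N}\int\big(e(u(t_0))+\Gamma\big)_+\exp\big(-\varepsilon|x-a|^2/T\big)\,dx .$$
The exponential factor is $1$ when $T=\infty$.

**Proposition 7.** *If $a\in\mathbb R^N$, $r>0$ and $t_0+r^2\le t<T-r^2$, then*
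$$\int_{t-r^2}^t\int_{B_r(a)}\big(|u_t|^2+r^{-2}D(u)\big)\le C\big(K(t_0)+\mathcal E(a,r)\big).$$

*Proof.* **Step 1: the weights.** Let $b=t+r^2<T$. For $x\in\mathbb R^N$ and times $s<b$, define
$$\rho=\sqrt{r^2+|x-a|^2},\qquad z=\frac{\varepsilon\rho^2}{b-s},\qquad\ell=\frac\rho{1+z},$$
$$\phi=e^{-z},\qquad\psi=-\partial_s\phi=\frac{z\,\phi}{b-s}=\frac{z^2\phi}{\varepsilon\rho^2}.$$
We have $|\nabla\rho|\le1$ and
$$\nabla z=\frac{2z}\rho\nabla\rho,\qquad\nabla\log\psi=\frac{2(1-z)}\rho\nabla\rho,\qquad\nabla\ell=\frac{1-z}{(1+z)^2}\nabla\rho .$$
Consequently
$$|\nabla\phi|^2\le4\varepsilon\phi\psi,\qquad\psi\le\frac\phi{\varepsilon\ell^2},\qquad|\nabla\psi|\le\frac{2\psi}\ell,\qquad|\nabla\ell|\le1.\tag{3.1}$$

**Step 2: a differential inequality.** Apply Lemma 6 with $g=f(x,u)$. By (2.7) with $\zeta=\phi$ and the chain rule for $F(x,u)$,
$$\frac d{ds}\int e(u)\phi+\int|u_t|^2\phi+\int e(u)\psi\le\Lambda\int|u_t||\nabla u||\nabla\phi|.$$
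Write
$$e(u)=\Big(\frac12-\frac1\theta\Big)\mathsf a(u)+\frac1\theta\,(u\cdot f-\theta F)+\frac1\theta\,\big(\mathsf a(u)-u\cdot f\big).$$
Use (H1) and (H3) on the first two terms, and (2.6) with $\zeta=\psi$ on the third. This gives
$$\int e(u)\psi\ge4c_0\int D(u)\psi-\Gamma\int\psi-\int|u||u_t|\psi-\Lambda\int|u||\nabla u||\nabla\psi| .$$
By (3.1), Young's inequality and the choice of $\varepsilon$,
$$\begin{aligned}
\Lambda|u_t||\nabla u||\nabla\phi|&\le\tfrac14|u_t|^2\phi+c_0|\nabla u|^2\psi,\\
|u||u_t|\psi&\le\tfrac14|u_t|^2\phi+\varepsilon^{-1}\ell^{-2}|u|^2\psi,\\
\Lambda|u||\nabla u||\nabla\psi|&\le c_0|\nabla u|^2\psi+\Lambda^2c_0^{-1}\ell^{-2}|u|^2\psi .
\end{aligned}$$
Therefore
$$\frac d{ds}\int e(u)\phi+\frac12\int|u_t|^2\phi+2c_0\int D(u)\psi\le C_1\int\ell^{-2}|u|^2\psi+\Gamma\int\psi.\tag{3.2}$$

**Step 3: absorbing the quadratic term.** Fix $s$ and $0<\delta\le1/2$. For $y\in\mathbb R^N$ let $B^y=B_{\delta\ell(y)}(y)$. By (3.1), on $B^y$ we have
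$$\tfrac12\le\ell/\ell(y)\le\tfrac32,\qquad e^{-2}\le\psi/\psi(y)\le e^2 .$$
The zero extension of $u(s)$ belongs to $H^1_{\rm loc}(\mathbb R^N)$. Lemma 5 on $B^y$ with $\eta=1$, multiplied by $\delta^2\psi(y)/|B^y|$, gives
$$\frac1{|B^y|}\int_{B^y}\ell^{-2}|u|^2\psi\le\frac{C\delta^2}{|B^y|}\int_{B^y}D(u)\psi+C\,\frac{U(y,\delta\ell(y))^2}{\ell(y)^2}\,\psi(y).\tag{3.3}$$

For fixed $x$, the set $\{y:x\in B^y\}$ contains $B_{\delta\ell(x)/2}(x)$ and is contained in $B_{2\delta\ell(x)}(x)$. On this set $\ell(y)$ is comparable to $\ell(x)$. Hence $\int_{\mathbb R^N}|B^y|^{-1}1_{B^y}(x)\,dy$ lies between two positive constants depending only on $N$.

Since $|y-a|\le\rho(y)$, Lemma 4 gives
$$U(y,\delta\ell(y))\le C\delta^{-\nu}(1+z)^\nu\,U(y,\rho(y))\le C\delta^{-\nu}(1+z)^\nu\,U(a,\rho(y)).$$
Integrate (3.3) over $y\in\mathbb R^N$, and then fix $\delta$ small. We obtain
$$C_1\int\ell^{-2}|u|^2\psi\le c_0\int D(u)\psi+C\int_{\mathbb R^N}(1+z)^{2+2\nu}\,\frac{U(a,\rho)^2}{\rho^2}\,\psi\,dy.\tag{3.4}$$

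**Step 4: integration in time.** For fixed $y$ we have $\psi\,ds=e^{-z}dz$. By (2.3), the integral over $s<b$ of the last term in (3.4) is therefore at most
$$C\int_{\mathbb R^N}\frac{U(a,\rho)^2}{\rho^2}\,dy\le CU(a,r)^2\,r^{4\beta}\int_{\mathbb R^N}\rho^{-2-4\beta}\,dy=C\,\mathcal E(a,r).$$
The last integral converges because $2+4\beta>N$.

Since $b<T$, the function $F(x,u)$ is bounded up to time $b$. Also $\int\phi\to0$ as $s\uparrow b$. Thus $\liminf_{s\uparrow b}\int e(u)\phi\ge0$. Insert (3.4) in (3.2), integrate over $(t_0,b)$, and use $\int_{t_0}^b\psi\,ds=\phi(t_0)$:
$$\int_{t_0}^b\!\!\int\Big(\tfrac12|u_t|^2\phi+c_0D(u)\psi\Big)\le\int\big(e(u(t_0))+\Gamma\big)\phi(t_0)+C\mathcal E(a,r)\le K(t_0)+C\mathcal E(a,r).$$
On $B_r(a)\times(t-r^2,t)$ we have $\varepsilon/2\le z\le2\varepsilon$, so $\phi\ge c$ and $\psi\ge cr^{-2}$ there. $\square$

## 4. Pointwise bounds

**Proposition 8.** *Let $R>0$ and $t_0+2R^2\le t_*<T-R^2$. Suppose that*
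$$K(t_0)\le\mathcal E(a,R)\quad\text{and}\quad\Gamma R^2\le U(a,R)\qquad\text{for all }a\in\mathbb R^N .$$
*Then $|u(x,t_*)|\le CU(x,R)$ for a.e. $x$.*

*Proof.* Let $J=[t_*-R^2,t_*]$.

**Step 1: averages are small at small scales.** Let $t\in J$, $a\in\mathbb R^N$ and $0<\lambda\le r\le R$. Then $K(t_0)\le\mathcal E(a,R)\le\mathcal E(a,r)$. Proposition 7 at scale $r$ provides a time $s\in(t-r^2,t)$ with
$$\int_{B_r(a)}D(u(s))\le C\mathcal E(a,r).$$
Proposition 7 at scale $R$ gives
$$\int_{B_R(a)}|u(t)-u(s)|^2\le r^2\int_{t-R^2}^t\int_{B_R(a)}|u_t|^2\le Cr^2\mathcal E(a,R).$$
Apply Lemma 5 to $u(s)$ on $B_\lambda(a)$, and divide by $\lambda^2\mathcal E(a,\lambda)=\lambda^NU(a,\lambda)^2$. With (2.3), we find for every $\eta\in(0,1]$
$$\frac1{\lambda^NU(a,\lambda)^2}\int_{B_\lambda(a)}|u(t)|^2\le C\Big[\eta^2+\eta^{1-p}\Big(\frac\lambda r\Big)^\sigma+\Big(\frac r\lambda\Big)^2\Big(\frac\lambda R\Big)^\sigma\Big].$$
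Choose first $\eta$ small, then the ratio $r/\lambda$ large, and then $\lambda/R$ small. It follows that for every $\kappa>0$ there is $c_\kappa\in(0,1]$, depending only on $\kappa$ and $N,m,p,q,\theta,\Lambda$, such that
$$\int_{B_\lambda(a)}|u(t)|\le\kappa\lambda^NU(a,\lambda)\qquad(a\in\mathbb R^N,\ t\in J,\ 0<\lambda\le c_\kappa R).\tag{4.1}$$

**Step 2: passing from one scale to the next.** We claim that, for a suitable $\kappa$, the following holds whenever $\lambda\le c_\kappa R$ and $[t-\lambda^2,t]\subset J$:
$$|u|\le U(\cdot,\lambda)\text{ on }\Omega\times[t-\lambda^2,t]\quad\Longrightarrow\quad|u(\cdot,t)|\le U(\cdot,2\lambda).\tag{4.2}$$
Assume the left side. We have $W\le W_\lambda$ a.e. and $\Gamma\lambda^2\le U(\cdot,\lambda)$. So (H3) gives $|f(y,u)|\le C\lambda^{-2}U(y,\lambda)$ on this time interval.

Apply Duhamel's formula from time $t-\delta\lambda^2$, where $0<\delta\le1$. By (2.1) and (2.4), the source contributes at most $C\delta\,U(x,\lambda)$ to $|u(x,t)|$. The linear term is at most
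$$C\delta^{-N/2}\lambda^{-N}\int e^{-|x-y|^2/(C\lambda^2)}\,|u(y,t-\delta\lambda^2)|\,dy\le C\delta^{-N/2}\kappa\,U(x,\lambda).$$
For the last inequality, cover $\mathbb R^N$ by the balls $B_\lambda(x+\lambda j/\sqrt N)$, $j\in\mathbb Z^N$, and use (4.1) and (2.4).

Since $U(x,\lambda)\le CU(x,2\lambda)$, we conclude that
$$|u(x,t)|\le C\big(\delta+\delta^{-N/2}\kappa\big)\,U(x,2\lambda).$$
Fixing $\delta$ small and then $\kappa$ small proves (4.2).

**Step 3: descending induction.** For $j\ge0$ let
$$\lambda_j=2^{-j}c_\kappa R,\qquad J_j=\Big[t_*-\sum_{i=1}^j\lambda_i^2,\ t_*\Big]\subset J .$$
Consider the statement "$|u|\le U(\cdot,\lambda_j)$ on $\Omega\times J_j$". It holds for large $j$, because $u$ is bounded on $\Omega\times J$ and $U(\cdot,\lambda_j)\to\infty$ uniformly. By (4.2), the statement for $j\ge1$ implies the statement for $j-1$. Hence it holds for $j=0$, and
$$|u(\cdot,t_*)|\le U(\cdot,c_\kappa R)\le CU(\cdot,R).\qquad\square$$

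**Proof of Theorem 2.** Let $\|u_0\|_\infty\le M$, and put
$$M_1=\sqrt m\,M+1,\qquad M_2=\Lambda M_1^p+\Gamma,\qquad t_1=\frac1{2\sqrt m\,M_2},\qquad t_0=\frac{t_1}2 .$$
For $|\xi|\le M_1$ we have $|f|\le M_2$ and $|F|\le M_1M_2$. Duhamel's formula and a continuation argument give $T>t_1$ and $|u|\le M_1$ up to time $t_1$.

Estimate (2.5) with $b=t_0$ then bounds $\int_{B_{\sqrt{t_0}}(a)}|\nabla u(t_0)|^2$ uniformly in $a$. Hence $K(t_0)\le K_0$, where $K_0$ depends only on the quantities allowed for $\tau_0$. Choose $\tau_0>0$ with
$$\tau_0\le\min(1,t_1,M_1^{1-p}),\qquad K_0\le\tau_0^{-\sigma/2},\qquad\Gamma\tau_0\le1 .$$

For $t\le t_1$ we have $W_{\sqrt\tau}\,h(|u|)\le M_1^{p-1}\le1/\tau$.

For $t>t_1$, take $t_*=t$ and $R=\sqrt\tau/2$. The last assertion of Lemma 4 shows that Proposition 8 applies. Thus $|u(x,t)|\le CU(x,\sqrt\tau)$, and so
$$h(|u(x,t)|)\le Ch\big(U(x,\sqrt\tau)\big)=\frac C{\tau\,W_{\sqrt\tau}(x)}.\qquad\square$$

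**Proof of Theorem 1.** After enlarging $\Lambda$ by a factor depending on $p$, (H1)–(H3) hold with
$$W=V,\qquad h(s)=s^{p-1},\qquad q=p,\qquad\theta=\frac{p+3}2,\qquad\Gamma=0 .$$

(a) The assertion for $t$ near $T$ is Theorem 2. The hypotheses are invariant under $u\mapsto T^\beta u(\sqrt T\,x,Tt)$, so for the other assertion we may assume $T=1$. Then $\tau_0(1-t)\le\tau\le1-t$, and the doubling property gives $V_{\sqrt{1-t}}\le C(\Lambda,\tau_0)V_{\sqrt\tau}$. The claim follows from Theorem 2.

(b) Enlarging $\Lambda$ again, we may take $W\equiv1$. Then $U=r^{-2\beta}$ and $\mathcal E=r^{-\sigma}$. We may assume $u_0\ne0$.

For small times $|f(x,u)|\le k|u|$ for some $k$, and iterating Duhamel's formula gives $|u(t)|\le e^{kt}S(t)|u_0|$. So $f(x,u)$ is square integrable for small times, and the $L^2$ theory gives $u(t_0)\to u_0$ in $H^1_0$ as $t_0\to0$. Since $F\ge0$, we can choose $t_0\le t/2$ with $K(t_0)\le\Lambda\|\nabla u_0\|_2^2$. Now apply Proposition 8 with $t_*=t$ and
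$$R=\tfrac12\min\Big(\sqrt t,\ \sqrt{T-t},\ \big(\Lambda\|\nabla u_0\|_2^2\big)^{-1/\sigma}\Big).\qquad\square$$

## 5. Proof of Theorem 3

We use two Liouville theorems. The first is due to Merle and Zaag ([12] for nonnegative solutions, [13] in general).

**Theorem (Merle–Zaag).** *Let $1<p<p_S$. If $v$ solves $v_t=\Delta v+|v|^{p-1}v$ on $\mathbb R^N\times(-\infty,0)$ and $|v|\le C(-t)^{-\beta}$, then $v$ is independent of $x$.*

We prove the second by the method of Giga and Kohn [6]. For self-similar solutions with $Q=|x|^d$, see Filippas and Tertikas [4].

**Lemma 9.** *Let $Q\ge0$ be locally Hölder continuous on $\mathbb R^N$ and positively homogeneous of degree $d>0$. Put $\gamma=\beta(1+d/2)$. Suppose that $v$ solves $v_t=\Delta v+Q|v|^{p-1}v$ on $\mathbb R^N\times(-\infty,0)$, and that for some $\nu\ge0$*
$$|v(x,t)|\le C(-t)^{-\gamma}\big(1+|x|/\sqrt{-t}\big)^\nu .$$
*Then $v\equiv0$.*

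*Proof.* The function $w(y,s)=e^{-\gamma s}v(e^{-s/2}y,-e^{-s})$ solves
$$w_s=\Delta w-\tfrac12y\cdot\nabla w-\gamma w+Q|w|^{p-1}w\qquad\text{on }\mathbb R^N\times\mathbb R .$$
By interior estimates for $v$, the functions $w,\nabla w,\nabla^2w,w_s$ grow at most polynomially in $y$ and are locally Hölder continuous, uniformly in $s$. Write $\langle g\rangle=\int_{\mathbb R^N}g\,e^{-|y|^2/4}dy$ and $Z=Q|w|^{p+1}$.

Suppose first that $w$ is stationary, and put
$$X=\langle w\,y\cdot\nabla w\rangle=\tfrac12\big\langle(\tfrac12|y|^2-N)w^2\big\rangle .$$
Test the equation with $w$, $|y|^2w$ and $y\cdot\nabla w$. Since $\operatorname{div}(yQ)=(N+d)Q$ in distributions, we get
$$\langle Z\rangle=\langle|\nabla w|^2+\gamma w^2\rangle,\qquad\langle|y|^2Z\rangle=\big\langle|y|^2(|\nabla w|^2+\gamma w^2)\big\rangle+2X,$$
$$\tfrac1{p+1}\big\langle(\tfrac12|y|^2-N-d)Z\big\rangle=\big\langle(1-\tfrac N2+\tfrac14|y|^2)|\nabla w|^2\big\rangle+\gamma X .$$
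Eliminating $Z$ and using $(p-1)\gamma-1=d/2$ gives
$$\Big(N+d-\frac{(p+1)(N-2)}2\Big)\langle|\nabla w|^2\rangle+\Big\langle\frac{p-1}4|y|^2|\nabla w|^2+\frac d2\,w\,y\cdot\nabla w+d\gamma\,w^2\Big\rangle=0 .$$
The first coefficient is positive because $p<p_S$. The second integrand is at least $cw^2$ with $c>0$, because $d^2/4<(p-1)d\gamma=d+d^2/2$. Hence $w=0$.

In general, the energy
$$E(s)=\Big\langle\tfrac12|\nabla w|^2+\tfrac\gamma2w^2-\tfrac1{p+1}Z\Big\rangle$$
is bounded and satisfies $E'=-\langle w_s^2\rangle$. So $\int_{\mathbb R}\langle w_s^2\rangle\,ds<\infty$. As $s_n\to\pm\infty$, subsequences of $w(\cdot,s_n+\cdot)$ therefore converge in $C^{2,1}_{\rm loc}$ to stationary solutions of polynomial growth, and these vanish. Thus $E(\pm\infty)=0$. It follows that $w_s\equiv0$, and hence $w\equiv0$. $\square$

We now prove Theorem 3. Constants may depend on $u$, $V$ and $\Omega$, and we write $\tau=T-t$. On $\Omega$ the potential $V$ is comparable to $W=\min(1,|P|^\alpha)$. For small $\tau$, Theorem 2 with $h(s)=s^{p-1}$ gives
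$$|u(x,t)|\le CU(x,\sqrt\tau),\qquad V|u|^{p-1}\le L/\tau\tag{5.1}$$
for some constant $L$.

We use the following standard compactness fact. Let $x_n\in\overline\Omega$ and $\tau_n\to0$. Along a subsequence, the domains $(\Omega-x_n)/\sqrt{\tau_n}$ converge to $\mathbb R^N$ or to a half-space. They satisfy a uniform exterior measure condition. Consider solutions of heat equations in these domains, with zero boundary values, such that the solutions and the sources are locally uniformly bounded. By the interior and boundary Hölder estimates [23, Chapter III, §10], their zero extensions are locally equicontinuous. Any limit is continuous and vanishes outside the limit domain. In the half-space case, odd reflection extends it to a solution on $\mathbb R^N$.

**Step 1: the rescaled solution tends to zero at a zero of $V$.** Let $a\in\overline\Omega$ with $P(a)=0$. Let $P_0$ be the lowest nonzero homogeneous part of $P(a+\cdot)$, and set
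$$Q=\chi(a)|P_0|^\alpha,\qquad d=\alpha\deg P_0>0,\qquad\gamma=\beta(1+d/2).$$
Then $V(x)\le C|x-a|^d$ on $\Omega$, and $W_r(a)\ge cr^d$ for $r\le1$. Moreover $r^{-d}V(a+ry)-Q(y)\to0$ as $r\to0$, uniformly for bounded $y$ with $a+ry\in\overline\Omega$. By (5.1) and (2.4),
$$\tau^\gamma|u(a+\sqrt\tau\,y,T-\tau)|\le C(1+|y|)^\nu\qquad(y\in\mathbb R^N).\tag{5.2}$$

For $\tau_n\to0$, a subsequence of $\tau_n^\gamma u(a+\sqrt{\tau_n}\,y,T+\tau_ns)$ converges to a function to which Lemma 9 applies. If $a\in\partial\Omega$, we first reflect the limit oddly and $Q$ evenly across the limiting hyperplane. This hyperplane contains the origin, so $Q$ remains homogeneous. Every limit is therefore zero, and
$$\tau^\gamma u(a+\sqrt\tau\,y,T-\tau)\to0\quad\text{as }\tau\to0,\text{ locally uniformly in }y.\tag{5.3}$$

**Step 2: $u$ is bounded near $a$.** Fix
$$n=\max(2L,\nu),\qquad\mu=\min(\beta/2,\,1/4),\qquad\eta=\frac{\mu}{2(2nN+4n^2)} .$$
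Let $\delta,\tau_1\in(0,1)$ be small numbers to be chosen, and let $x_0\in B:=B_{\sqrt{\tau_1}}(a)$. For $0<\tau\le\tau_1$ define
$$\Phi(x,t)=\delta\,\tau_1^{\mu-\gamma}\,\tau^{-\mu}(1+\zeta)^n,\qquad\zeta=\eta|x-x_0|^2/\tau .$$
Direct computation gives $\tau\Phi_t=\big(\mu+\frac{n\zeta}{1+\zeta}\big)\Phi$ and $\tau\Delta\Phi\le(2nN+4n^2)\eta\,\Phi$. Hence
$$\Phi_t-\Delta\Phi\ge\frac1\tau\Big(\frac\mu2+\frac{n\zeta}{1+\zeta}\Big)\Phi .$$

Where $\zeta\ge1$, the bracket is at least $L$. Where $\zeta\le1$, we have $|x-a|\le C\sqrt{\tau_1}$, so $V\le C\tau_1^{d/2}$ and
$$\tau V\Phi^{p-1}\le C\delta^{p-1}(\tau/\tau_1)^{1-\mu(p-1)}\le\mu/2 .$$
The last inequality holds once $\delta$ is fixed small, independently of $\tau_1$ and $x_0$. So $\Phi$ is a supersolution of
$$v_t=\Delta v+\min\big(V|v|^{p-1},\,L/\tau\big)\,v\qquad\text{in }\Omega\times(T-\tau_1,T).$$
By (5.1), both $u$ and $-u$ solve this equation.

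Since $2n>\nu$, (5.2) and (5.3) allow us to fix $\tau_1$ so small that $|u|\le\Phi$ at time $T-\tau_1$, for every $x_0\in B$. The comparison principle gives $|u|\le\Phi$ up to time $T$. Evaluating at $x=x_0$, we find
$$|u|\le C\tau^{-\mu}\quad\text{and hence}\quad V|u|^{p-1}\le C_2\tau^{-1/2}\qquad\text{in }(B\cap\Omega)\times(T-\tau_1,T).$$
Thus $e^{2C_2\sqrt\tau}|u|$, extended by zero, is a subsolution of the heat equation in $B\times(T-\tau_1,T)$. It is square integrable there, because $\mu\le1/4$. The local maximum estimate for subsolutions shows that $u$ is bounded near $a$ up to time $T$.

The zero set of $V$ in $\overline\Omega$ is compact, so $u$ is bounded on a neighborhood of it. Outside that neighborhood $V\ge c>0$. Hence (5.1) implies (1.2).

**Step 3: the exact constant.** Put
$$\Theta(\tau)=\tau\max_{\overline\Omega}V|u(\cdot,T-\tau)|^{p-1}.$$
Comparison with the ODE $y'=\|V\|_\infty y^p$ gives $\|u(t)\|_\infty\ge c\tau^{-\beta}$. By Step 2, for small $\tau$ this norm is attained where $V\ge c$. So $\Theta(\tau)\ge c_1>0$ for small $\tau$.

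Take any sequence $\tau_k\to0$, and points $x_k$ at which the maximum in $\Theta(\tau_k)$ is attained. Along a subsequence $x_k\to a$, and $V(a)>0$ by Step 2. Along a further subsequence, $\tau_k^\beta u(x_k+\sqrt{\tau_k}\,y,T+\tau_ks)$ converges to a solution $v$ of $v_s=\Delta v+V(a)|v|^{p-1}v$ in the limit domain, with
$$|v|\le C(-s)^{-\beta},\qquad V(a)|v(0,-1)|^{p-1}=\lim_k\Theta(\tau_k)\ge c_1 .$$

Apply the Merle–Zaag theorem to $V(a)^\beta v$, after odd reflection if needed. It shows that $v$ is independent of $y$. Since $v\not\equiv0$, the half-space case cannot occur, and
$$V(a)|v(s)|^{p-1}=\frac\beta{s_0-s}\qquad\text{for some }0\le s_0\le\beta/c_1 .$$
Along this subsequence we therefore have, for each fixed $j\ge1$,
$$\lim_k\Theta(\tau_k)\le\beta,\qquad\liminf_k\Theta(j\tau_k)\ge jV(a)|v(-j)|^{p-1}\ge\frac{j\beta}{j+\beta/c_1}.$$
The original sequence was arbitrary, so
$$\frac{j\beta}{j+\beta/c_1}\le\liminf_{\tau\to0}\Theta(\tau)\le\limsup_{\tau\to0}\Theta(\tau)\le\beta .$$
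Letting $j\to\infty$ gives $\Theta(\tau)\to\beta$. $\square$
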